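\documentclass[11pt, a4paper, leqno]{amsart}
\usepackage{amssymb}
\title{Semi-algebraic $p$-adic quotients up to semi-algebraic bijection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\begin{abstract}
We prove that it is undecidable whether two quotients of $p$-adic semi-algebraic sets by semi-algebraic equivalence relations are isomorphic, and that these quotients admit no complete Borel invariant. The reason is that they remember differential equations: locally and up to maps with bounded fibres, we classify the sets of balls of semi-algebraic ultrametrics by filtered Nash manifolds.
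\end{abstract}
\maketitle

The semi-algebraic sets over a finite extension $K$ of $\Q_p$ were classified by R.~Cluckers \cite{C}:
\begin{quote}\textit{Up to semi-algebraic bijection, the infinite semi-algebraic sets are $K,K^2,K^3,\ldots$, and no two of these are equivalent.}
\end{quote}

This was later extended to subanalytic sets \cite{C2} and to further expansions of $K$ \cite{DH}, and the definable sets of $\Z$-groups were classified in \cite{CH}. Over $\R$, the classification by dimension and Euler characteristic also covers quotients by semi-algebraic equivalence relations, because each quotient has a semi-algebraic set of representatives \cite{vdD}. Over $K$ the quotients form a much larger class, which contains the value group, the set of balls and the spaces of lattices. E.~Hrushovski, B.~Martin and S.~Rideau \cite{HMR} proved that every quotient embeds in a product of an affine space and spaces of lattices. Their theorem does not say when two quotients are in semi-algebraic bijection.

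We show that this question has no answer of the kind found in \cite{C,CH}. No algorithm decides it (Theorem \ref{undec}), and no Borel assignment of invariants settles it (Theorem \ref{borel}), even for countable quotients. We also determine the geometry responsible. Every semi-algebraic ultrametric gives, on a dense open set, a filtration of the tangent bundle which is compatible with Lie brackets. All such filtrations with rational weights occur. The filtration determines the ultrametric locally up to a bounded error, and it can be recovered from the bare set of balls (Theorem \ref{class}). The main step is to identify infinitesimal balls with subgroups of a group of automorphisms of a field of Puiseux series, and to show that these subgroups are almost graded.

Theorem \ref{class} is a $p$-adic relative of the ball--box theorem \cite{NSW} and of Pansu's rigidity theorem \cite{P} in sub-Riemannian geometry, from which we borrow the device of privileged coordinates \cite{B}. Definable metrics in o-minimal structures were studied by E.~Walsberg \cite{W}. Quotients of multiplicative groups were used in \cite{HHM} to exhibit new imaginaries in analytic expansions. Coding integers by solutions of differential equations is an old idea, see \cite{DL}. The orbit relations in Theorem \ref{borel} are familiar from the classification of torsion-free abelian groups \cite{HT}.

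Write $v$ for the valuation of $K$, $R$ for its valuation ring, $\pi$ for a uniformizer and $q$ for the size of the residue field. The valuation of a tuple is the minimum over its entries, and $\N=\{0,1,2,\ldots\}$. \emph{Semi-algebraic} means definable with parameters in the language of rings, and \emph{Nash} means semi-algebraic and analytic. A \emph{quotient} is a set $X/E$ with $X\subset K^m$ and the equivalence relation $E$ both semi-algebraic. For instance $\N=(R\setminus\{0\})/R^\times$ is a quotient, and so are finite products and disjoint unions of quotients. A map between quotients is semi-algebraic if the preimage of its graph is. Semi-algebraic bijections are called \emph{isomorphisms}.

\begin{definition}
Let $U\subset K^m$ be nonempty, compact and open, with $m\geq1$. An \emph{ultrametric} on $U$ is a symmetric semi-algebraic function $d:U\times U\to\N\cup\{\infty\}$ such that each condition $d(x,y)\geq n$ is an equivalence relation and the classes of $x$, for $n\in\N$, form a basis of open neighbourhoods of $x$. These classes are the \emph{$d$-balls of level $n$}. We write $B(d)$ for the set of pairs consisting of $n\in\N$ and a $d$-ball of level $n$. It is a countable quotient.
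\end{definition}

\begin{example}\label{pfaff}
Let $U\subset R^m$, and let $\omega$ be a tuple of $1$-forms whose coefficients are polynomials over $R$ in the coordinates and in the inverses of those coordinates which are units on $U$. Put
\[
d_\omega(x,y)\geq n\iff v(y-x)\geq n\ \text{ and }\ v(\omega_x(y-x))\geq 2n.
\]
Since $y\equiv x$ implies $\omega_y\equiv\omega_x$ modulo $\pi^n$, this defines an ultrametric.
\end{example}

\begin{definition}
A \emph{filtration} on $U$ is a family of subbundles $D_a$, $a>0$, of the tangent bundle with $[D_a,D_b]\subset D_{a+b}$, of the form
\[
D_a=\operatorname{span}\{\xi_i\mid a_i\leq a\},
\]
where $\xi_1,\ldots,\xi_m$ is a frame of Nash vector fields and the \emph{weights} $a_i$ are positive rational numbers.
\end{definition}

We use the following known facts.

\begin{lemma}\label{facts}\leavevmode
\begin{enumerate}
\item[(i)] \cite{M,PR} A semi-algebraic set is a Boolean combination of conditions ``$f=0$'' and ``$f$ is an $N$th power'', with $f$ polynomial. Extensions of $p$-adically closed fields of the same $p$-rank are elementary, and a relatively algebraically closed subfield of such a field is an elementary subfield.
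\item[(ii)] \cite{SvdD} Off a proper algebraic subset, a semi-algebraic subset of $K^m$ is open and a semi-algebraic function is analytic.
\item[(iii)] \cite{D} For a semi-algebraic family of sets $A_n\subset R^m$, the series $\sum_n\vol(A_n)t^n$ is rational, and its denominator is a product of factors $1-q^it^j$.
\item[(iv)] \textup{(Mal'cev, see \cite[Ch.~10]{Kh})} Let $\mathfrak n$ be a nilpotent Lie algebra over $\Q$ and $H$ a subgroup of $\exp\mathfrak n$. The elements $\eta$ such that $\exp(k\eta)\in H$ for some integer $k\geq1$ form a Lie subalgebra.
\end{enumerate}
\end{lemma}

In each argument we fix a countable, relatively algebraically closed subfield $K_0\subset K$ over which all the data are defined. A point $x\in K^m$ is \emph{generic} if its coordinates are algebraically independent over $K_0$. Generic points are dense, and a first-order property over $K_0$ which holds at a generic point holds in a neighbourhood of it.

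Fix a generic $x$, and let $F$ be the algebraic closure of $K_0(x)$ in $K$. Evaluation at $x$ identifies $F$ with the germs of Nash functions defined over $K_0$. The corresponding germs of vector fields form the space $T$ of derivations of $F$ over $K_0$, and $\eta\mapsto\eta(x)$ identifies $T$ with $F^m$. Let
\[
\cP=\bigcup_{e\geq1}F((z^{1/e})).
\]
We write $\ord$ for the order in $z$ and $\m$ for the set of series of positive order. The \emph{residue} of a series of nonnegative order is its constant term. Extend $v$ by $v(cz^a+\cdots)=a\nu+v(c)$, where $\nu=v(z)$ exceeds all integers, and put $\ord(a\nu+j)=a$ for $j\in\Z$. Then $\cP$ is $p$-adically closed, and both $\cP$ and $K$ are elementary extensions of $F$. We interpret all sets, maps and quotients in $\cP$. In particular, a nonempty definable set of values which is bounded below has a minimum.

The series $\sum_{a>0}z^a\eta_a$, with $a\in\frac1e\Z$ and $\eta_a\in T$, form a Lie algebra of derivations of $\cP$; here $\eta_a$ acts on coefficients. Their exponentials form a group $G_e$, and we put $G=\bigcup_eG_e$. The elements of $G$ are automorphisms of $\cP$ over $K_0$ which preserve the value of every element. If $\log g=z^a\eta+(\text{higher terms})$, we say that $g$ has \emph{leading term} $z^a\eta$. In that case, for every tuple $y$ with residue $s$,
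\begin{equation}\label{lead}
gy-y=z^a\eta(s)+(\text{higher terms}).
\end{equation}
By successive approximation, $g\mapsto gx$ is a bijection from $G$ onto $x+\m^m$. Conjugate elements of $G$ have the same leading term.

\begin{lemma}\label{scale}
For each semi-algebraic set $A$ over $K_0$ there is $N\geq1$ with the following property. If $e\geq1$ and $c$ is the $N$th power of a nonzero rational number, then the substitution $\sigma_c:z^{1/e}\mapsto cz^{1/e}$ preserves the set of points of $A$ with coordinates in $F((z^{1/e}))$.
\end{lemma}
\begin{proof}
Take $N$ from Lemma \ref{facts}(i). A nonzero element of $\cP$ is an $N$th power exactly when its lowest coefficient is an $N$th power in $F$, and $\sigma_c$ multiplies this coefficient by a power of $c$.
\end{proof}

A \emph{filtration of $T$} is defined like a filtration on $U$, using a basis $\xi_1,\ldots,\xi_m$ over $F$, except that we allow positive real weights. For rational $r>0$ it gives a subgroup
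\[
L_r=\Big\{g\in G\ \Big|\ \log g=\sum_az^a\eta_a\text{ with }\eta_a\in D_{a/r}\text{ for all }a\Big\}.
\]
For a word $I=(i_1,\ldots,i_l)$, possibly empty, put $\xi_I=\xi_{i_1}\cdots\xi_{i_l}$ and $a_I=a_{i_1}+\cdots+a_{i_l}$. Let $W_a$ be the $F$-span of the operators $\xi_I$ with $a_I\leq a$. Then $W_aW_b\subset W_{a+b}$. For an additive map $P:F\to\cP$ and a polynomial $\varphi=\sum c_JY^J$ over $\cP$, put
\[
\langle P,\varphi\rangle=\sum c_JP(x^J).
\]
Thus $\langle\xi_I,\varphi\rangle=(\xi_I\varphi)(x)$ and $\langle g\xi_I,\varphi\rangle=(\xi_I\varphi)(gx)$. Fix an integer $M\geq\max a_i/\min a_i$.

\begin{lemma}\label{priv}
If $\eta\in T\setminus D_a$, there is a polynomial $\varphi$ over $F$ of degree at most $M$ with $\langle\eta,\varphi\rangle=1$ and $\langle W_a,\varphi\rangle=0$.
\end{lemma}
\begin{proof}
By the bracket condition, $W_a$ is spanned by the ordered products $\xi_1^{k_1}\cdots\xi_m^{k_m}$ of weight at most $a$. Distinct ordered products are linearly independent, because their symbols are. Hence $\eta\notin W_a$. As $a<\max a_i$, the operators in $W_a$ have order at most $M$. The pairing between differential operators of order at most $M$ and polynomials of degree at most $M$ is perfect.
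\end{proof}

Let $d$ be an ultrametric on $U\ni x$. For each value $\mu\geq0$, the set
\[
H_\mu=\{g\in G\mid d(x,gx)\geq\mu\}
\]
is the stabilizer in $G$ of the $d$-ball of level $\mu$ around $x$. Since $d$ induces the topology, $d(x,y)$ has positive order exactly when $y\in x+\m^m$, and $H_\mu$ contains all elements whose logarithm has large enough order. The next proposition is the core of the paper.

\begin{proposition}\label{box}
There is a filtration $D$ of $T$ such that
\[
H_{r\nu}\subset L_r\subset H_{r'\nu}\qquad\text{for all rational }r>r'>0.
\]
Its weights are rational. It is the only filtration with the following two properties:
\begin{enumerate}
\item[(i)] if $z^a\eta$ is the leading term of an element of $H_\nu$, then $\eta\in D_a$;
\item[(ii)] if $\eta\in D_a$ and $b>a$ is rational, then $\exp(z^b\eta)\in H_\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $N$ from Lemma \ref{scale} for the set $\{(y,y',t)\mid d(y,y')\geq v(t)\}$. For rational $a>0$ put
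\[
\h_a=\{\eta\in T\mid\exp(kz^a\eta)\in H_\nu\text{ for some integer }k\geq1\}.
\]

\textbf{Step 1.} \textit{The $\h_a$ are $\Q$-subspaces with $[\h_a,\h_b]\subset\h_{a+b}$. If $h\in H_\nu$ and $\log h=\sum z^a\eta_a$, then $\eta_a\in\h_a$ for all $a$.}

Fix $e$. The group $H_\nu\cap G_e$ contains the normal subgroup of elements of order at least $b_0$, for some $b_0$, and the quotient of $G_e$ by this subgroup is nilpotent. By Lemma \ref{facts}(iv), the logarithms of the elements of $G_e$ which have a power in $H_\nu$ form a Lie algebra over $\Q$. Let $c=(1+p)^N$. The substitution $\sigma_c$ fixes $x$ and multiplies $z$ by a unit, so it normalizes $H_\nu\cap G_e$. It acts on $z^aT$ by the scalar $c^{ea}$. These are distinct rational numbers, and only finitely many exponents are below $b_0$. So the Lie algebra is graded, which proves Step 1.

\textbf{Step 2.} \textit{If $a<b$, then $F\h_a\subset\h_b$.}

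Let $h=\exp(kz^a\eta)\in H_\nu$ and $f\in F$. The substitution $\rho:z\mapsto z(1+fz^{b-a})$ is an automorphism of $\cP$ which fixes $F$ and all values. Hence $\rho(hx)$ and $h^{-1}\rho(hx)$ lie in the $d$-ball of level $\nu$ around $x$. We have
\[
h^{-1}\rho(hx)-x=h^{-1}\big(\rho(hx)-hx\big)=kaf\,z^b\eta(x)+(\text{higher terms}).
\]
So, unless $f\eta=0$, some element of $H_\nu$ has leading term $kafz^b\eta$. By Step 1, $f\eta\in\h_b$.

Now put $D_a=\bigcap_{b>a}\h_b$ for real $a>0$. By Steps 1 and 2 these are $F$-subspaces, increasing and right continuous in $a$, with $\h_a\subset D_a$ and $[D_a,D_b]\subset D_{a+b}$. For large $a$ we have $D_a=T$. The minimum of $v(y-x)$ over the $d$-ball of level $\nu$ around $x$ has positive order, so $D_a=0$ for small $a$. Thus $D$ is a filtration of $T$.

\textbf{Step 3.} \textit{The two inclusions hold.}

Applying the automorphism $z\mapsto z^r$ of $\cP$, we may take $r=1$. Step 1 gives $H_\nu\subset L_1$. By removing leading terms one at a time, we write any element of $L_1$ as a finite product of elements $\exp(z^a\eta)$ with $\eta\in D_a$, times an element of arbitrarily high order. So it suffices to show that such an $\exp(z^a\eta)$ lies in $H_{r'\nu}$.

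Choose a rational $r''$ with $r'<r''<1$. Then $\eta\in\h_{a/r''}$, and applying $z\mapsto z^{r''}$ gives $\exp(kz^a\eta)\in H_{r''\nu}$ for some $k\geq1$. Let $e$ be a common denominator of $a$ and $r''$, and apply $\sigma_c$ with $c=k^{-N}$. This changes the level $r''\nu$ by an integer, so
\[
\exp(k^{1-Nea}z^a\eta)\in H_{r'\nu}.
\]
The element $\exp(z^a\eta)$ is a power of this one.

Properties (i) and (ii) follow from the inclusions, and they determine $D$ by right continuity.

\textbf{Step 4.} \textit{The weights are rational.}

Apply Lemma \ref{priv} to $\xi_i$, with $a<a_i$ so close to $a_i$ that $W_a$ contains every $\xi_I$ with $a_I<a_i$. Let $\varphi$ be the resulting polynomial. Any $g\in L_1$ is a series $\sum_bz^bP_b$ with $P_b\in W_b$, so $\ord\varphi(gx)\geq a_i$. For $g=\exp(z^b\xi_i)$ we have $\ord\varphi(gx)=b$, and $g\in H_\nu$ when $b>a_i$. Hence the minimum of $v(\varphi(y))$ over the $d$-ball of level $\nu$ around $x$ has order $a_i$. The order of a value is rational.
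\end{proof}

We call $D$ the \emph{filtration of $d$ at $x$}. If $D$ is a filtration on $U$, we say that $d$ has \emph{type} $D$ when its filtration at every generic point, for every choice of $K_0$, is the germ of $D$. For example, by (i) and (ii) the filtration of $d_\omega$ at a generic point is $0$ for $a<1$, the kernel of $\omega$ for $1\leq a<2$, and $T$ for $a\geq2$.

\begin{cor}\label{compare}
Let $D,D'$ be the filtrations of $d,d'$ at $x$, and suppose that $D'_a=D_{\alpha a}$ for all $a$, where $\alpha>0$ is rational. Then there is a ball around $x$ such that $d'-\alpha d$ is bounded on its pairs of distinct points.
\end{cor}
\begin{proof}
For $g\neq1$, Proposition \ref{box} gives $\ord d(x,gx)=\sup\{r\mid g\in L_r\}$, and likewise for $d'$. Since $L'_{\alpha r}=L_r$, the difference $d'(x,y)-\alpha d(x,y)$ has order $0$ for $y\in x+\m^m$, $y\neq x$. For the other points $y$ both terms have order $0$. After clearing the denominator of $\alpha$, these differences form a definable set of values contained in $\Z$. It has a minimum and a maximum, so it is finite. The resulting bound is a first-order property of $x$ over $K_0$, and therefore holds near $x$ in $K^m$.
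\end{proof}

\begin{lemma}\label{realize}
Every filtration $D$ on $U$ is the type of an ultrametric.
\end{lemma}
\begin{proof}
Put $A=M\max a_i$. For $y\in U$ and $n\geq1$, let $\Lambda_n(y)$ be the set of polynomials $\varphi$ of degree at most $M$ such that
\[
v\big((\xi_I\varphi)(y)\big)+a_In\geq0\qquad\text{for all words $I$ with }a_I\leq A.
\]
These words include all those of length at most $M$, so the linear forms $\varphi\mapsto(\xi_I\varphi)(y)$ span the dual space. Hence $\Lambda_n(y)$ is a lattice, locally constant in $y$. Define $d(y,y')\geq n$ to mean $\Lambda_k(y)=\Lambda_k(y')$ for $1\leq k\leq n$. Testing on multiples of $Y_j-y_j$ shows that this implies $v(y'-y)\geq n\min a_i-c$ for a constant $c$. So $d$ is an ultrametric. We check (i) and (ii) of Proposition \ref{box} at a generic $x$.

For (ii), let $\eta\in D_a$, $b>a$ and $g=\exp(z^b\eta)$. Let $1\leq\mu\leq\nu$, put $r=\ord\mu\leq1$, and take $\varphi\in\Lambda_\mu(x)$. Then $\ord\langle P,\varphi\rangle\geq-rw$ for all $w$ and all $P\in W_w$. For $w\leq A$ this holds by definition, and for $w>A$ it holds because the words of weight at most $A$ span the dual space. It follows that
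\[
\langle g\xi_I-\xi_I,\varphi\rangle=\sum_{k\geq1}\frac{z^{kb}}{k!}\langle\eta^k\xi_I,\varphi\rangle
\]
has order greater than $-ra_I$. Thus $\Lambda_\mu(x)\subset\Lambda_\mu(gx)$. The same inclusion for $g^{-1}$, transported by $g$, gives equality. So $g\in H_\nu$.

For (i), let $h$ have leading term $z^a\eta$ with $\eta\notin D_a$, and take $\varphi$ from Lemma \ref{priv}. For rational $b$ slightly larger than $a$ we have $W_b=W_a$, so $z^{-b}\varphi\in\Lambda_\nu(x)$. But $\varphi(hx)$ has order $a$, so $z^{-b}\varphi\notin\Lambda_\nu(hx)$. Hence $h\notin H_\nu$.
\end{proof}

\begin{theorem}\label{class}
Every filtration is the type of an ultrametric, and every ultrametric has a type on each member of a family of balls with dense union. Let $d,d'$ be ultrametrics of types $D,D'$ on $U,U'\subset K^m$. The following are equivalent.
\begin{enumerate}
\item[(i)] For some ball $V\subset U$ there is a semi-algebraic map $B(d|_V)\to B(d')$ with fibres of bounded size.
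\item[(ii)] For some ball $V\subset U$ there are a Nash open embedding $s:V\to U'$ and a rational $\alpha>0$ such that $d'(s(y),s(y'))-\alpha d(y,y')$ is bounded for $y\neq y'$ in $V$.
\item[(iii)] For some ball $V\subset U$ there are a Nash open embedding $s:V\to U'$ and a rational $\alpha>0$ such that the differential of $s$ carries $D_{\alpha a}$ onto $D'_a$ for all $a$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion is Lemma \ref{realize}. For the second, the filtration of $d$ at a generic point spreads to a filtration $D$ on a ball around it. By Lemma \ref{realize} and Corollary \ref{compare}, on a smaller ball $d$ differs by a bounded amount from an ultrametric of type $D$. Such a change does not affect the filtration at any generic point.

(iii)$\Rightarrow$(ii). Since $s(gx)=g\,s(x)$, the pullback of $d'$ has the pulled back filtration. Apply Corollary \ref{compare} and shrink $V$.

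(ii)$\Rightarrow$(i). Let $m_n(y)$ be the volume of the $d$-ball of level $n$ around $y$. Fix $y$. By Lemma \ref{facts}(iii), on the residue classes modulo some $N$ the sequence $m_n(y)$ is eventually a nonzero exponential polynomial with positive bases. It is decreasing, so $m_n(y)/m_{n+1}(y)$ is bounded in $n$. The functions $m_n$ are locally constant, so by Baire's theorem the bound is uniform on some smaller ball $V$. Then, for fixed $k$, a $d$-ball of level $n$ contains boundedly many $d$-balls of level $n+k$ which meet $V$. For a large constant $c$, send the ball of level $n$ around $y$ to the ball of level $\max(0,\lfloor\alpha n\rfloor-c)$ around $s(y)$. By (ii) this map is well defined and has bounded fibres.

(i)$\Rightarrow$(iii). Let $x\in V$ be generic, and let $C$ be the ball of level $\nu$ around $x$. Let $C'$ be its image, of level $\nu'$, and put $\alpha=\ord\nu'$. The stabilizer of $C'$ in $G$ contains $H_\nu$ with finite index. If $\alpha=0$, this stabilizer is $G$, which is impossible because $D_a=0$ for small $a$. So $\alpha>0$. Choose $y\in C'$, and let $s\in F^m$ be its residue.

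\textbf{Claim.} \textit{The point $s$ is generic.}

Suppose it is not. If $\ord$ is nontrivial on $K_0(y)$, let $K_1=K_0(y)$. Otherwise $K_0(y)\cong K_0(s)$, and we let $K_1=K_0(y,z)$. In both cases the residue field of $K_1$ for $\ord$ has transcendence degree less than $m$ over $K_0$; in the first case this is Abhyankar's inequality. The algebraic closure $K_2$ of $K_1$ in $\cP$ is an elementary subfield. Its value group is pure and contains $\Z$ and an infinite element, so it contains $\nu'$. Thus $C'$ is defined over $K_2$, and each of its finitely many preimages has a point in $K_2^m$. A point of $C$ has residue $x$, which has transcendence degree $m$. This contradiction proves the claim.

Hence $s$ is the germ at $x$ of a Nash open embedding. The points $s$ and $x$ give the same $F$, $T$ and $G$, and the differential of $s$ is the resulting identification of vector fields. Write $y=gs$ with $g\in G$, and let $H'_\mu$ be the groups attached to $d'$ and $s$. The stabilizer of $C'$ is $gH'_{\nu'}g^{-1}$. So $H_\nu$ and $H'_{\nu'}$ have the same leading terms up to nonzero integer factors. For small rational $\varepsilon>0$ we have $L'_{\alpha+\varepsilon}\subset H'_{\nu'}\subset L'_{\alpha-\varepsilon}$. With Proposition \ref{box}(i) and (ii), this gives $D_a=D'_{a/\alpha}$ for all $a$.
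\end{proof}

We turn to undecidability. It needs a version of the last implication in which the target has larger dimension, and a way to recognize integers. Let $S=B(d_{dw})$, where $dw$ is taken on the set $R\times R^\times$ with coordinates $(w,t)$.

\begin{lemma}\label{curve}
Let $\omega$ and $U$ be as in Example \ref{pfaff}, and suppose that there is a semi-algebraic injection $S\to B(d_\omega)\times\N$. Let $x\in R\times R^\times$ be generic and $\eta=\partial/\partial t\in T$. Then there is a point $s\in U(F)$ with $\eta(s)\neq0$ and $\omega_s(\eta(s))=0$.
\end{lemma}
\begin{proof}
Let $C$ be the ball of level $\nu$ around $x$. Its image consists of a value and a $d_\omega$-ball $C'$, whose level has some order $\alpha$. An element of $G$ stabilizes $C$ if and only if it stabilizes $C'$. Choose $y\in C'$, and let $s$ be its residue.

The element $\exp(z^b\partial/\partial w)$ stabilizes $C'$ if $b>2\alpha$, and it moves $C$ if $b<2$. Hence $\alpha\geq1$. The element $g=\exp(z^{3/2}\eta)$ stabilizes $C$, so $\ord\omega_y(gy-y)\geq2\alpha>3/2$. By \eqref{lead}, $\omega_s(\eta(s))=0$.

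Next, $C'$ is defined by a formula in $x$ and $z$, and depends on $z$ only through $v(z)$. Apply Lemma \ref{scale} to this formula, with $c=(1+p)^N$ and with $e$ a denominator for $y$. We get $\sigma_cy\in C'$. For any series $f$ with residue $f_0$, the series $\sigma_cf-f$ and $f-f_0$ have the same order. Therefore $\ord(y-s)\geq\alpha$, and so $\ord(\omega_y-\omega_s)\geq\alpha$. From $\ord\omega_y(\sigma_cy-y)\geq2\alpha$ we then get $\ord\omega_s(\sigma_cy-y)\geq2\alpha$, whence $\ord\omega_s(y-s)\geq2\alpha$.

Suppose that $\eta(s)=0$. Then $g=\exp(z^{1/2}\eta)$ fixes $s$ and $\omega_s$. Applying $g-1$ to $y-s$ and to $\omega_s(y-s)$ gives $\ord(gy-y)>\alpha$ and $\ord\omega_s(gy-y)>2\alpha$. Hence also $\ord\omega_y(gy-y)>2\alpha$. So $g$ stabilizes $C'$, although it moves $C$. This is a contradiction.
\end{proof}

\begin{lemma}\label{euler}
Let $k$ be a field of characteristic $0$ and $\beta\in k$. The equation
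\[
t^2\,\frac{du}{dt}=(\beta t-1)u-1
\]
has a solution algebraic over $k(t)$ if and only if $\beta\in\N$. In that case it has a solution in $\Z[t]$.
\end{lemma}
\begin{proof}
The mean of the conjugates of an algebraic solution is a rational solution. Comparing orders shows that it has no finite pole, so it is a polynomial $\sum u_jt^j$. The equation says that $u_0=-1$ and $u_{j+1}=(\beta-j)u_j$. This sequence terminates exactly when $\beta\in\N$.
\end{proof}

\begin{theorem}\label{undec}
For every computably enumerable set $A\subset\N$ there are families $(X_\lambda)_{\lambda\in R}$ and $(Y_\lambda)_{\lambda\in R}$ of countable quotients, definable without parameters, such that for $\lambda\in\N$
\[
X_\lambda\text{ is isomorphic to }Y_\lambda\iff\lambda\in A.
\]
In particular, no algorithm decides whether two given quotients are isomorphic.
\end{theorem}
\begin{proof}
By Matiyasevich's theorem \cite{Mat} there is a polynomial $Q$ over $\Z$ such that $\lambda\in A$ if and only if $Q(\lambda,\beta)=0$ for some $\beta\in\N^r$. On $U=R\times R^\times\times R^r\times R^r$, with coordinates $(w,t,\beta,u)$, let $\omega_\lambda$ consist of the forms
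\[
dw,\qquad Q(\lambda,\beta)\,dt,\qquad d\beta_i,\qquad t^2du_i-\big((\beta_it-1)u_i-1\big)dt\qquad(1\leq i\leq r).
\]
Put $X_\lambda=B(d_{\omega_\lambda})\times\N$ and $Y_\lambda=X_\lambda\sqcup S$.

Suppose that $Q(\lambda,\beta)=0$ with $\beta\in\N^r$. Take solutions $u_i\in\Z[t]$ from Lemma \ref{euler}, and let $s(w,t)=(w,t,\beta,u(t))$. This map preserves the valuation of differences. It pulls $dw$ back to $dw$, and the other forms back to $0$. Its coefficients are integers, so if $y'\equiv y$ modulo $\pi^n$, then $s(y')-s(y)\equiv ds_y(y'-y)$ modulo $\pi^{2n}$. Hence $s$ is an isometry for $d_{dw}$ and $d_{\omega_\lambda}$, and it induces an injection $\iota:S\to B(d_{\omega_\lambda})$. We obtain an isomorphism $Y_\lambda\to X_\lambda$ by sending $C\in S$ to $(\iota(C),0)$, sending $(\iota(C),j)$ to $(\iota(C),j+1)$, and fixing the remaining points of $X_\lambda$.

Conversely, an isomorphism embeds $S$ in $X_\lambda$. Lemma \ref{curve} then gives a derivation $\eta$ of $F$ and a point $s=(w,t,\beta,u)\in U(F)$ with $\eta(s)\neq0$ and $\omega_{\lambda,s}(\eta(s))=0$. If $\eta(t)$ were $0$, these equations would give $\eta(s)=0$. So $\eta(t)\neq0$ and $Q(\lambda,\beta)=0$. The field $F$ has transcendence degree $1$ over the field $k$ of constants of $\eta$. Thus $\beta_i\in k$, and $u_i$ is algebraic over $k(t)$ and solves the equation of Lemma \ref{euler} with $\beta=\beta_i$. Hence $\beta\in\N^r$ and $\lambda\in A$.
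\end{proof}

Finally we rule out invariants. Represent $\lambda\in\PP^1(K)$ by a pair $(\lambda_1,\lambda_2)$ of valuation $0$. On $(R^\times)^2$ put
\[
\theta_\lambda=\lambda_1\frac{dx_1}{x_1}+\lambda_2\frac{dx_2}{x_2},\qquad Z_\lambda=B(d_{\theta_\lambda}).
\]
The $Z_\lambda$ form a semi-algebraic family of quotients of a subset of $K^3$.

\begin{theorem}\label{borel}
If $\lambda,\mu$ lie in one orbit of $\mathrm{GL}_2(\Z)$, then $Z_\lambda$ and $Z_\mu$ are isomorphic. If $Z_\lambda$ and $Z_\mu$ are isomorphic, then $\lambda,\mu$ lie in one orbit of $\mathrm{GL}_2(\Q)$. Consequently, no Borel map from $\PP^1(K)$ to a standard Borel space is a complete invariant for isomorphism of the $Z_\lambda$. This relation is not even Borel reducible to eventual equality of binary sequences.
\end{theorem}
\begin{proof}
Write $y_i=x_i(1+u_i)$. For $n\geq1$, the condition $d_{\theta_\lambda}(x,y)\geq n$ says that $v(u)\geq n$ and $v(\lambda_1u_1+\lambda_2u_2)\geq2n$. The monomial map given by a matrix in $\mathrm{GL}_2(\Z)$ acts on such $u$ by that matrix, modulo $\pi^{2n}$. This proves the first statement.

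For the second, all rational points lie in one orbit, so by symmetry we may assume that $\lambda_1,\lambda_2$ are linearly independent over $\Q$. The type of $d_{\theta_\lambda}$ has weights $1$ and $2$, with $D_1=\ker\theta_\lambda$. By Theorem \ref{class} there are a Nash open embedding $s=(s_1,s_2)$ of a ball and a nonzero Nash function $f$ with $s^*\theta_\mu=f\theta_\lambda$. Both $s^*\theta_\mu$ and $\theta_\lambda$ are closed, so $f$ is killed by $\xi=\lambda_2x_1\partial_1-\lambda_1x_2\partial_2$. So are the coefficients of its minimal polynomial over $K(x_1,x_2)$. If $\xi$ kills a nonzero fraction in lowest terms, then its numerator and denominator are eigenvectors of $\xi$ with the same eigenvalue. Distinct monomials have distinct eigenvalues, so the fraction is constant. Hence $f$ is constant.

Fixing $x_2$ gives an identity
\[
\mu_1\frac{ds_1}{s_1}+\mu_2\frac{ds_2}{s_2}=f\lambda_1\frac{dx_1}{x_1}
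\]
on an algebraic curve. Its residue at a place above $x_1=0$ shows that $f\lambda_1\in\Q\mu_1+\Q\mu_2$. The same holds for $f\lambda_2$. The rational matrix so obtained is invertible because $\lambda_1,\lambda_2$ are independent.

Thus all isomorphism classes in $\PP^1(K)$ are countable. A complete Borel invariant, restricted to the points $(\lambda_1:1)$ with $\lambda_1\in\Z_p$, would be invariant under the ergodic map $\lambda_1\mapsto\lambda_1+1$. It would therefore be constant on a set of full measure, which is absurd.

If the relation were reducible to eventual equality, it would be hyperfinite, and so would the orbit relation of $\mathrm{PSL}_2(\Z)$ on $\PP^1(\Q_p)$. But this group is not amenable, and its action preserves an atomless probability measure and is free off a countable set. The orbit relation of such an action is not hyperfinite. For these facts see \cite[\S1]{JKL}.
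\end{proof}

\begin{remark}
Theorem \ref{class} is local, and it concerns sets of balls up to maps with bounded fibres. Theorems \ref{undec} and \ref{borel} show that there can be no effective or Borel classification of all quotients up to isomorphism. Our arguments use exponentials of derivations and quantifier elimination, and neither is available over $\F_q((t))$. The question in \cite{C} about the definable sets of that field is not answered here.
\end{remark}

\end{document}
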